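\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\uH}{\underline{H}}
\newcommand{\uP}{\underline{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

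\begin{document}

\title[Twining characters]{Twining characters of affine Lie algebras at non-critical and regular critical highest weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the trace of a diagram automorphism $\sigma$ on an irreducible highest weight module $L(\nu)$ of an affine Lie algebra. This trace is the twining character $\ch^\sigma L(\nu)$. It arises, for instance, from the loop group of a non-simply connected group. Each component of such a loop group contains an element $\sigma_c$ which acts as a diagram automorphism, and the characters on that component are twining characters.

For integrable modules the answer is a formula of Kac--Weyl type. Wendt \cite{W} proved it for the automorphisms $\sigma_c$ by geometric means. An algebraic proof for all diagram automorphisms is due to Fuchs, Ray, Schellekens and Schweigert \cite{FSS}, \cite{FRS}. Naito \cite{N1} extended the formula to non-critical weights which are dominant for their integral Weyl group. In all these cases the numerator is an alternating sum over a group. For $\sigma=1$ more is known, since Kashiwara and Tanisaki \cite{KT} treated every non-critical weight.

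At the critical level, already the case $\sigma=1$ is the subject of a conjecture of Feigin and Frenkel; see \cite{AF} and compare \cite{L1}. The published cases include the block of the vacuum module \cite{FG}, modules which are integrable over the underlying finite dimensional Lie algebra \cite{A}, and subgeneric blocks and antidominant composition factors \cite{AF}. We understand that Dhillon and Yang have announced a proof for $\sigma=1$ by localization methods. We have not seen a written account, and we claim no priority over it.

We compute $\ch^\sigma L(\nu)$, for an arbitrary diagram automorphism $\sigma$, in the following two ranges.
\begin{itemize}
\item Every $\sigma$-fixed non-critical weight of every affine Lie algebra (Theorem \ref{A}). The weight may be singular or non-integral, and the level may be any non-critical complex number. The answer is given by Kazhdan--Lusztig polynomials with unequal parameters.
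\item Every $\sigma$-fixed regular critical weight, integral or not, of every untwisted affine Lie algebra (Theorem \ref{B}). For $\sigma=1$ this proves the Feigin--Frenkel multiplicity conjecture in all regular blocks (Corollary \ref{FF}).
\end{itemize}
The formulas of Wendt and Naito are the dominant case of Theorem \ref{A}. Outside this case a twining character need not be a character of the orbit Lie algebra, as we show in the appendix.

One would like a formula for all $\sigma$-fixed weights, and we fall short of this. Singular critical weights are not covered, nor are critical weights of twisted affine Lie algebras. A non-trivial $\sigma_c$ fixes no regular critical weight, so for these automorphisms our results cover exactly the non-critical weights.

The proof of Theorem \ref{A} is an equivariant form of the homological approach to Kazhdan--Lusztig theory due to Vogan \cite{V} and Cline, Parshall and Scott \cite{CPS}. That unequal parameters describe traces of automorphisms is an insight of Lusztig; see \cite{L2}, \cite{E}, and \cite{LV} for real groups. For Theorem \ref{B} we tensor with integrable modules to pass from negative to critical level, and from critical to positive level. Changing the level in this way is an old device \cite{KT}. Here the positivity of the multiplicities in both tensor products determines each critical character up to a power series in $e^{-\delta}$. We find this series by following the action of the center along a gallery of alcoves.

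Section \ref{prelim} fixes notation and recalls a parity theorem. Section \ref{zuck} describes the effect of Zuckerman functors on twining characters. The two character formulas are derived in sections \ref{noncrit} and \ref{crit}. The appendix lists the parameters for the automorphisms $\sigma_c$.

\section{Affine Lie algebras and twining characters}\label{prelim}

\subsection{Diagram automorphisms}
Let $\g=\n^-\oplus\h\oplus\n$ be an affine Kac--Moody algebra with simple roots $\alpha_i$, $i\in I$, and smallest positive imaginary root $\delta$. Put $q=e^{-\delta}$. Let $\sigma$ be a symmetry of the Dynkin diagram. It lifts to an automorphism of $\g$ of finite order which permutes the Chevalley generators $e_i,f_i$ and preserves $\h$ and the invariant form \cite{FSS}. We choose $\rho$ fixed by $\sigma$ and write $w\cdot\kappa=w(\kappa+\rho)-\rho$.

We work in category $\cO$, with Verma modules $M(\kappa)$, simple modules $L(\kappa)$ and duality $X\mapsto X^\vee$. A \emph{$\sigma$-module} is a module $X$ with an operator $\tau$ of finite order such that $\tau(am)=\sigma(a)\tau(m)$. Its twining character is
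$$\ch^\sigma X=\sum_{\sigma\kappa=\kappa}\tr(\tau|X_\kappa)\,e^\kappa .$$
On $X^\vee$ we use the inverse transpose of $\tau$. If $\sigma\kappa=\kappa$, we let $\tau$ fix the highest weight vectors of $M(\kappa)$ and $L(\kappa)$, and we set
$$[\kappa]^\sigma=\ch^\sigma M(\kappa)=e^\kappa\Big/\sum_i(-1)^i\ch^\sigma\textstyle\bigwedge^i\n^- .$$
For any $\sigma$-module one has $\ch^\sigma X=\sum t_\kappa\ch^\sigma L(\kappa)$, where $t_\kappa$ is the trace of $\tau$ on the multiplicity space of $L(\kappa)$ in $X$. Every statement below may also be applied to the identity automorphism. In that case we omit the superscript $\sigma$.

\subsection{Integral Weyl groups and Hecke algebras}
Let $\nu$ be a $\sigma$-fixed weight. It is \emph{critical} if $(\nu+\rho,\delta)=0$, and \emph{regular} if $(\nu+\rho,\beta)\ne0$ for all real roots $\beta$. Throughout, either $\nu$ is non-critical, or $\g$ is untwisted and $\nu$ is regular and critical.

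Let $(W,S)$ be the integral Weyl group of $\nu$, with its own length function $\ell$. We identify $S$ with the set of simple integral roots. The block $\cO_\Lambda$ of $\nu$ has highest weights $\Lambda=W\cdot\nu$ in the non-critical case and $\Lambda=W\cdot\nu+\Z\delta$ in the critical case. A non-critical $\Lambda$ contains a unique dominant or a unique antidominant weight $\lambda$, whose stabilizer $W_\lambda$ is a finite standard parabolic subgroup \cite{KT}. By uniqueness $\lambda$ is $\sigma$-fixed, and $\Lambda^\sigma=W^\sigma\cdot\lambda$.

The fixed group $W^\sigma$ is a Coxeter group. Its generators are the longest elements $w_J$, where $J\subset S$ runs over the $\sigma$-orbits for which $W_J$ is finite. Let $\eps$ be its sign character, so that $\eps(w_J)=-1$. It acts on twining characters by $w[\kappa]^\sigma=[w\cdot\kappa]^\sigma$.

The restriction of $\ell$ is a weight function on $W^\sigma$ \cite{L2}. The corresponding Hecke algebra has a basis $H_x$, $x\in W^\sigma$, and
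$$(H_{w_J}+v^{d})(H_{w_J}-v^{-d})=0,\qquad d=\ell(w_J).$$
Put $C_J=H_{w_J}+v^d$. The Kazhdan--Lusztig basis consists of the bar-invariant elements $\uH_y=\sum_{x\le y}h_{x,y}H_x$ with $h_{y,y}=1$ and $h_{x,y}\in v\Z[v]$ for $x<y$. We write
$$P^\sigma(x,y)=h_{x,y}(1).$$

\subsection{Homology and parity}
For a $\sigma$-module $X$ in $\cO_\Lambda$ we define a formal sum
$$h(X)=\sum_{\kappa\in\Lambda^\sigma}h_\kappa(X)\,e_\kappa,\qquad
h_\kappa(X)=\sum_i(-v)^i\tr\big(\tau|H_i(\n^-,X)_\kappa\big).$$
The space $H_i(\n^-,X)_\kappa$ is dual to $\Ext^i(X,M(\kappa)^\vee)$. Setting $v=1$ and $e_\kappa=[\kappa]^\sigma$ turns $h(X)$ into $\ch^\sigma X$. We have $h(M(\kappa))=e_\kappa$ and
\begin{equation}\label{tri}
h(L(\kappa))\in e_\kappa+\sum_{\kappa'<\kappa}v\C[v]\,e_{\kappa'} .
\end{equation}

Define the parity $|\kappa|\in\Z/2$ of $\kappa\in\Lambda$ as follows. In the non-critical case, $|x\cdot\lambda|=\ell(x)$ for $x$ shortest in $xW_\lambda$. In the critical case fix any $\lambda\in\Lambda$ and put $|x\cdot\lambda+n\delta|=\ell(x)$. This is well defined, because $\lambda$ is regular and translations have even length. In both cases $|s\cdot\kappa|=|\kappa|+1$ whenever $s\in S$ moves $\kappa$.

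We say that $X$ \emph{has parity $a$} if $H_i(\n^-,X)_\kappa=0$ unless $i\equiv|\kappa|+a$. The function $h$ is additive on extensions of modules of the same parity. We need the following known theorem, in which $\sigma$ plays no role.

\begin{Theorem}\label{parity}
If $\kappa$ is non-critical, then $L(\kappa)$ has parity $|\kappa|$.
\end{Theorem}

For finite dimensional Lie algebras this is due to Soergel \cite{S1}. For integral non-critical blocks of untwisted affine algebras it is contained in \cite{SVV}: the truncated blocks are standard Koszul, with graded multiplicities given by parabolic Kazhdan--Lusztig polynomials. By Fiebig's theorem \cite{F}, a non-critical block, together with its Verma modules, depends only on $(W,S)$, on $W_\lambda$, and on whether $\lambda$ is dominant or antidominant. Since $W$ is finite or a product of affine Weyl groups, the general case follows by the K\"unneth formula.

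In particular, non-critical simple modules of the same parity have no extensions.

\section{Zuckerman functors}\label{zuck}

In this section $J\subset S$ is a $\sigma$-orbit with $W_J$ finite, and $d=\ell(w_J)$.

\subsection{Reduction to a Levi subalgebra}\label{twist}
For $K\subset I$ of finite type, let $\Delta_K$ be the root system, $w_K$ the longest element, and $\fl=\n_K^-\oplus\h\oplus\n_K$ the Levi subalgebra. We use the twisting functor
$$T_KX=H_0(\n_K^-,\C[N_K^-]\otimes X),$$
with the action of $\g$ twisted by the standard lift of $w_K$ \cite{Ar}, \cite{AS}. It is a composite of the rank one functors $T_iX=X[f_i^{-1}]/X$, twisted by $s_i$.

If $\Delta_K$ contains no integral root, then $T_K$ is an equivalence $\cO_\Lambda\to\cO_{w_K\cdot\Lambda}$. It sends Verma, dual Verma and simple modules of highest weight $\kappa$ to those of highest weight $w_K\cdot\kappa$. Conjugation by $w_K$ identifies the two Coxeter systems.

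The rank one formula shows that $T_K$ commutes with tensoring by integrable modules. It also shows that a central element which kills $X$ kills $T_KX$. If $K$ is $\sigma$-stable, then $T_K$ takes $\sigma$-modules to $\sigma$-modules. It respects our normalization of $\tau$, since $T_KM(\kappa)$ is generated by the class of $1\otimes v_\kappa$, where $v_\kappa$ is the highest weight vector. So $T_K$ merely relabels $h(X)$.

\begin{Lemma}\label{move}
After applying such equivalences for $\sigma$-orbits in $I$, we may assume that $J\subset\Delta_K$ for a $\sigma$-orbit $K$ of finite type, and that one of the following holds:
\begin{enumerate}
\item[(a)] $J=K$, and $K$ has type $A_1^d$ or $A_2$;
\item[(b)] $K=\{i,j\}$ has type $A_2$, $J=\{\alpha_i+\alpha_j\}$, and $\alpha_i,\alpha_j$ are not integral.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $w_J\neq1$ is $\sigma$-fixed, there is an orbit $K$ of finite type with $w_J\alpha_i<0$ for $i\in K$. The positive integral roots inverted by $w_J$ are sums of elements of $J$. So if $\Delta_K$ contains an integral root, it contains an element of $J$, and hence all of $J$. In an affine diagram, an orbit of finite type is either discrete or a single $A_2$. This gives (a) or (b).

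Otherwise put $\gamma=\sum_{\beta\in J}\beta$ and $a=\sum_{i\in K}\alpha_i$. Then $w_J\gamma=-\gamma$ and $w_Ja=a-c\gamma$ with $c>0$. Hence $(a,\gamma)>0$, and $w_K\gamma=\gamma-c'a$ with $c'>0$. We apply $T_K$ and use induction on the height of $\gamma$.
\end{proof}

\subsection{The functors $Z_b$}
A module is \emph{$J$-finite} if all its composition factors $L(\kappa)$ satisfy $s\cdot\kappa<\kappa$ for all $s\in J$. It is \emph{$s$-free} if none of its composition factors is $s$-finite. Let $\cO^J$ be the category of $J$-finite modules. Let $ZX$ be the largest $J$-finite quotient of $X$, and let $Z_b$ be the left derived functors of $Z$. In the situation of Lemma \ref{move} we compute them in a truncation of the block. This truncation is defined by upper bounds on the coefficients of the $\alpha_i$ with $i\notin K$, and it has enough projectives.

Let $\fl\oplus\fu^\pm$ be the two parabolic subalgebras. Let $L_K(\kappa)$ be the simple $\fl$-module of highest weight $\kappa$, and $N(\kappa)$ the $\g$-module induced from it. The category $\cO^J$ is a highest weight category whose standard objects are the $J$-finite modules $N(\kappa)$. For such $\kappa$ and for $X\in\cO^J$,
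\begin{equation}\label{parab}
\Ext^i_{\cO^J}(X,N(\kappa)^\vee)=H_i(\n^-,X)_\kappa^*.
\end{equation}

In case (a) we have $Z_bX=H_b(\fl',\h\cap\fl';\C[L']\otimes X)$. Here $\fl'=[\fl,\fl]$, and $L'$ is the corresponding simply connected group. The following properties are standard \cite{EW}, \cite{KV}; their proofs involve only the finite dimensional algebra $\fl'$.
\begin{enumerate}
\item[(Z1)] $Z_b=0$ for $b>2d$. If $X$ is $J$-finite, then $Z_bX=X\otimes H_b(\fl',\h\cap\fl')$.
\item[(Z2)] $Z_b$ commutes with tensoring by integrable modules. A central element which kills $X$ kills $Z_bX$.
\item[(Z3)] $(Z_bX)^\vee\cong Z_{2d-b}(X^\vee)$, and $(LZ\,X)^\vee\cong LZ(X^\vee)[-2d]$ in the derived category.
\end{enumerate}
The isomorphisms in (Z3) come from Poincar\'e duality, which identifies $Z_{2d-b}$ with the $b$-th derived functor $R^b\Gamma$ of the largest $J$-finite submodule. The derived statement follows because $R\Gamma$ is then concentrated in degree $2d$ on projectives. Since $\sigma$ acts trivially on $\bigwedge^{2d}(\fl/\h)$, the first isomorphism in (Z3) commutes with $\tau$.

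In case (b), the equivalence $T_i$ carries $J$ to $\{\alpha_j\}$. So there we may use these properties after forgetting $\sigma$. The functor $Z$ is defined intrinsically. Hence $Z_b$ still takes $\sigma$-modules to $\sigma$-modules, and all natural maps commute with $\tau$.

If $J=\{s\}$ and $X$ is $s$-free, then $Z_0X=Z_2X=0$. So $U_s=Z_1$ is an exact functor on $s$-free modules.

\subsection{The action on twining characters}
For $\kappa\in\Lambda^\sigma$, the number $(\kappa+\rho,\beta^\vee)$ is the same for all $\beta\in J$. We define an operator $c_J$ on our formal sums. If $w_J\cdot\kappa=\kappa$, put $c_Je_\kappa=0$. If $\kappa'=w_J\cdot\kappa<\kappa$, put
$$c_Je_\kappa=v^{-d}e_\kappa-e_{\kappa'},\qquad c_Je_{\kappa'}=v^de_{\kappa'}-e_\kappa .$$

\begin{Prop}\label{Z}
Let $X$ be a $\sigma$-module in $\cO_\Lambda$.
\begin{enumerate}
\item[(i)] If $X$ is $J$-finite, then $h(X)$ is a formal combination of the elements $e_\kappa-v^de_{w_J\cdot\kappa}$ with $w_J\cdot\kappa<\kappa$. In particular $(1+w_J)\ch^\sigma X=0$.
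\item[(ii)] We have
\begin{align*}
\sum_b(-1)^b\ch^\sigma Z_bX&=(1-w_J)\ch^\sigma X,\\
\sum_b(-1)^b\ch Z_bX&=\sum_{w\in W_J}(-1)^{\ell(w)}w\ch X .
\end{align*}
\item[(iii)] If $X$ has parity $a$ and each $Z_bX$ has parity $a+b$, then
$$\sum_b(-v)^bh(Z_bX)=v^d\,c_Jh(X).$$
The second hypothesis follows from the first if only one $Z_bX$ is non-zero.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $N(\kappa)$ be $J$-finite. The homology $H_*(\n_K^-,L_K(\kappa))$ has one line of weight $w\cdot\kappa$ in degree $\ell(w)$ for each $w\in W_J$. Suppose that $\kappa$ is $\sigma$-fixed. Only the lines for $w=1$ and $w=w_J$ are $\tau$-stable. We claim that $\tau$ acts on the latter by $(-1)^{d-1}$.

In case (a) this line is the product of $\bigwedge^d\n_K^-$ and the lowest weight line. The lowest weight vector is $\prod_{i\in K} f_i^nv_\kappa$, or $f_i^nf_j^{2n}f_i^nv_\kappa=f_j^nf_i^{2n}f_j^nv_\kappa$, and it is fixed. On $\bigwedge^d\n_K^-$ we get the sign of a $d$-cycle for $A_1^d$, and $+1$ for $A_2$. In case (b) the line is given by the singular vector in the Verma module of $\fl$. The Shapovalov element has a non-zero multiple of $(f_if_j)^n$ as its image in $\C[f_i,f_j]$ \cite[4.12]{H}. So it is fixed, and the claim follows.

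(i) A simple $J$-finite module is a quotient of some $N(\kappa)$. So the composition factors of $X$ over $\fl$, and hence those of $H_j(\fu^-,X)$, are finite dimensional in case (a). In case (b) they are not Verma modules. Each block of $\fl$ has at most one such simple module, so $H_j(\fu^-,X)$ is a direct sum of modules $L_K(\kappa)$ as above. In the spectral sequence for $H_i(\n_K^-,H_j(\fu^-,X))$, each weight occurs for only one $i$. Now (i) follows from the claim.

(ii), (iii) We compute $\Ext^n(X,N(\kappa)^\vee)$ in two ways. The Bernstein--Gelfand--Gelfand resolution of $L_K(\kappa)$, which has two terms in case (b), gives a spectral sequence
\begin{equation}\label{ss1}
\bigoplus_{w\in W_J,\ \ell(w)=j}\Ext^i(X,M(w\cdot\kappa)^\vee)\ \Longrightarrow\ \Ext^{i+j}(X,N(\kappa)^\vee).
\end{equation}
The operator $\tau$ lifts to this resolution (see \cite{N2}). By the claim it acts on the generator of the last term by $(-1)^{d-1}$. Secondly, by \eqref{parab} there is a Grothendieck spectral sequence
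\begin{equation}\label{ss2}
H_i(\n^-,Z_bX)_\kappa^*\ \Longrightarrow\ \Ext^{i+b}(X,N(\kappa)^\vee).
\end{equation}
Under the hypotheses of (iii), both degenerate by parity. Taking traces on the dual spaces gives
$$h_\kappa(X)-v^dh_{w_J\cdot\kappa}(X)=\sum_b(-v)^bh_\kappa(Z_bX).$$
This is the coefficient of $e_\kappa$ in (iii), and the other coefficients follow from (i). Taking Euler characteristics, with or without traces, needs no degeneration and gives (ii).

Finally, if only one $Z_bX$ is non-zero, then \eqref{ss2} degenerates. So \eqref{ss1} gives the parity of $Z_bX$ at the weights $\kappa$ above, and the proof of (i) gives it at the weights $w\cdot\kappa$.
\end{proof}

\begin{Prop}\label{pure}
If $\nu$ is non-critical, all composition factors of $Z_bL(\nu)$ have parity $|\nu|+b$. In particular $Z_bL(\nu)$ is semisimple.
\end{Prop}

\begin{proof}
We use the usual argument for parity complexes \cite{CPS}, \cite{JMW}. Say that a complex $Y$ over $\cO^J$ has left parity $a$ if $\Hom(Y,N(\kappa)^\vee[n])=0$ unless $n\equiv|\kappa|+a$. Define right parity in the same way, using $\Hom(N(\kappa)[n],Y)$. By Theorem \ref{parity} and \eqref{parab}, a $J$-finite module $L(\kappa)$ has left and right parity $|\kappa|$. The complex $Y=LZ\,L(\nu)$ has left parity $a=|\nu|$ by \eqref{ss1}, and right parity $a$ by (Z3).

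Pass to the quotient category attached to a finite upward closed set of weights. This does not change these groups for $\kappa$ in the set. In the quotient, a complex of left parity $a+1$ is an iterated extension of objects $N(\kappa)[n]$ with $n\equiv|\kappa|+a+1$. So it has no non-zero map to a complex of right parity $a$.

Let $\kappa$ be maximal such that $L(\kappa)$ occurs in the cohomology of $Y$. There are maps $N(\kappa)[n]\to Y\to N(\kappa)^\vee[n]$ with non-zero composite, and necessarily $n\equiv|\kappa|+a$. The kernel of $N(\kappa)\to L(\kappa)$ has left parity $|\kappa|+1$. Hence the first map factors through $L(\kappa)[n]$. Dually, so does the second. Thus $L(\kappa)[n]$ is a direct summand of $Y$, and we continue with its complement.
\end{proof}

\section{Character formulas at non-critical level}\label{noncrit}

Let $\Lambda$ be non-critical. Call $\sum a_jv^j\in\C[v,v^{-1}]$ \emph{symmetric} if $a_{-j}=\overline{a_j}$ for all $j>0$. A symmetric element of $v\C[v]$ is zero.

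\begin{Lemma}\label{sym}
For $\nu\in\Lambda^\sigma$ we have $c_Jh(L(\nu))=\sum_\kappa a_{\nu\kappa}h(L(\kappa))$ with symmetric coefficients $a_{\nu\kappa}$.
\end{Lemma}

\begin{proof}
Let $t_{b,\kappa}$ be the trace of $\tau$ on the multiplicity space of $L(\kappa)$ in $Z_bL(\nu)$. Propositions \ref{Z} and \ref{pure} give the formula with $a_{\nu\kappa}=\sum_b(-1)^bv^{b-d}t_{b,\kappa}$. In case (a) of Lemma \ref{move}, property (Z3) gives $t_{2d-b,\kappa}=\overline{t_{b,\kappa}}$. In case (b) we have $J=\{s\}$. If $L(\nu)$ is $s$-free, the coefficients are constant. If it is $s$-finite, then $c_Jh(L(\nu))=(v+v^{-1})h(L(\nu))$ by Proposition \ref{Z}(i).
\end{proof}

\subsection{Antidominant blocks}
Let $\lambda\in\Lambda$ be antidominant. For $x\in W^\sigma$, let $x'$ be the shortest element of $xW_\lambda$, and put
$$\pi(H_x)=\eps(x)\,v^{\ell(x)-\ell(x')}e_{x\cdot\lambda}.$$
The map $\pi$ is the projection onto the antispherical module for $W_\lambda^\sigma$. By the definition of $c_J$, it satisfies $\pi(C_JH)=c_J\pi(H)$. It kills $\uH_y$ unless $y=y'$. For $y=y'$, the element $b_y=\eps(y)\pi(\uH_y)$ has the triangular form \eqref{tri} with $\kappa=y\cdot\lambda$. We claim that
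\begin{equation}\label{graded}
h(L(y\cdot\lambda))=b_y .
\end{equation}

There are finitely many weights of $\Lambda$ below $y\cdot\lambda$, and we use induction on their number. For $y=1$ we have $L(\lambda)=M(\lambda)$. Otherwise choose $J$ with $z=w_Jy<y$. Then $z=z'$ and $z\cdot\lambda<y\cdot\lambda$. We expand $c_Jb_z=c_Jh(L(z\cdot\lambda))$ once by Lemma \ref{sym} and once in the Kazhdan--Lusztig basis. The highest term of this element is $-e_{y\cdot\lambda}$, so we get
$$-h(L(y\cdot\lambda))+\sum_ua_ub_u=-b_y+\sum_ua'_ub_u .$$
Here $u\cdot\lambda<y\cdot\lambda$, and all $a_u$ and $a'_u$ are symmetric. The coefficients of $h(L(y\cdot\lambda))-b_y$ lie in $v\C[v]$. By triangularity so does each $a_u-a'_u$, which therefore vanishes. This proves \eqref{graded}.

\subsection{Dominant blocks}
Let $\lambda\in\Lambda$ be dominant, and let $(g_\nu)$ be the basis dual to the elements $h(L(\nu))$. By \eqref{tri},
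$$g_\nu\in e_\nu^*+\sum_{\kappa>\nu}v\C[v]\,e_\kappa^*,$$
and this sum is finite. By Lemma \ref{sym}, the operator $c'_J=v^d+v^{-d}-c_J^t$ has symmetric matrix coefficients in the basis $(g_\nu)$.

Let $w_\lambda$ be the longest element of $W_\lambda$. For $x\in W^\sigma$ shortest in $xW_\lambda$, identify $e^*_{x\cdot\lambda}$ with $H_x\uH_{w_\lambda}$. This turns $c'_J$ into left multiplication by $C_J$. The elements $\uH_y$, with $y$ longest in $yW_\lambda$, form a basis of the same triangular shape as $(g_\nu)$. The induction above, started from $g_\lambda=e_\lambda^*=\uH_{w_\lambda}$, now gives $g_{y\cdot\lambda}=\uH_y$.

Setting $v=1$ in both cases, we obtain our first formula.

\begin{Theorem}\label{A}
Let $\g$ be any affine Lie algebra and $\sigma$ any diagram automorphism. Every $\sigma$-fixed non-critical weight has the form $y\cdot\lambda$, where $y\in W^\sigma$ and $\lambda$ is $\sigma$-fixed and either antidominant or dominant.
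\begin{enumerate}
\item[(i)] If $\lambda$ is antidominant and $y$ is shortest in $yW_\lambda$, then
$$\ch^\sigma L(y\cdot\lambda)=\sum_{x\in W^\sigma}\eps(xy)P^\sigma(x,y)\,\ch^\sigma M(x\cdot\lambda).$$
\item[(ii)] If $\lambda$ is dominant, the twining characters of the simple modules are determined by the unitriangular system
$$\ch^\sigma M(x\cdot\lambda)=\sum_yP^\sigma(x,y)\,\ch^\sigma L(y\cdot\lambda),\qquad x\in W^\sigma,$$
where $y$ runs over the elements of $W^\sigma$ which are longest in $yW_\lambda$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
For $y\ne1$ we have $\sum_x\eps(x)P^\sigma(x,y)=0$. So for regular dominant $\lambda$, part (ii) gives $\ch^\sigma L(\lambda)=\sum_{x\in W^\sigma}\eps(x)[x\cdot\lambda]^\sigma$. This is the formula of \cite{W}, \cite{FSS} and \cite{N1}. In particular, the twining character of an integrable module $L(\eta)$ is invariant under the $\sigma$-fixed elements of the Weyl group of $\g$.
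\end{Remark}

\section{Character formulas at the critical level}\label{crit}

From now on $\g$ is untwisted, and $\nu$ is regular, critical and $\sigma$-fixed.

\subsection{Alcoves}\label{alc}
The group $W$ is the affine Weyl group of the finite root system formed by the integral roots modulo $\delta$. It acts on a real affine space on which the integral roots are affine functions and $\delta=1$. Let $A^+$ be the fundamental alcove.

Choose a special vertex of $A^+$ as the origin. Let $W_0$ be its stabilizer, $w_0$ the longest element, $R^+$ the positive roots of $W_0$, $Q^\vee$ the coroot lattice, and $\rho^\vee$ half the sum of the positive coroots. The \emph{box} $\Pi$ is given by $0<\alpha<1$ for the simple roots $\alpha\in R^+$. Put
$$\cB=\{x\in W\mid x^{-1}A^+\subset\Pi\}.$$

\emph{There is a unique choice of the origin and of $x\in\cB$ for which $\lambda=x^{-1}\cdot\nu$ is dominant for $W_0$.} Indeed, $\nu+\rho$ determines a Weyl chamber. The boxes for this chamber, with corners at the special points, tile the space, so exactly one of them contains $A^+$. The conditions say that $x(0)$ is the corner of this box and that $xA^+$ is its alcove at that corner. By uniqueness, $\sigma$ fixes the origin, $x$ and $\lambda$. We keep this origin and this $\lambda$, and we put $\mu=w_0\cdot\lambda$.

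The same argument applies to the alcoves of $\g$ itself. The linear part of $\sigma$ fixes a regular vector, so it preserves a chamber. Therefore $\sigma$ fixes a special node of the diagram of $\g$. (A non-trivial $\sigma_c$ does not.) We realize $\g$ as the affinization of a simple Lie algebra $\bar\g$ using this node. Then $\sigma$ is induced by a diagram automorphism of $\bar\g$. Let $\bar\h$ be the Cartan subalgebra of $\bar\g$.

To the alcove $B=u^{-1}A^+$ we attach the weight $\kappa(B)=u\cdot\lambda$. Reflecting an alcove to the positive side of a hyperplane strictly increases its weight. Moreover
\begin{equation}\label{transl}
\kappa(B+\gamma)=\kappa(B)+(\lambda+\rho,\gamma)\delta\qquad(\gamma\in Q^\vee).
\end{equation}
The \emph{type} of a weight in $\Lambda$ is its class modulo $\Z\delta$. Since $\lambda$ is regular, the types correspond to the alcoves modulo $Q^\vee$. The stabilizer of any special vertex of $A^+$ permutes the types simply transitively.

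An element $z=uw_0$ is longest in $zW_0$ if and only if $u^{-1}A^+$ lies in the dominant chamber. A translate of an alcove of $\Pi$ lies in this chamber only if the translation is dominant, and a dominant translation does not decrease the length. Hence:
\begin{equation}\label{short}
\parbox{0.82\textwidth}{If $x\in\cB$, $z$ is longest in $zW_0$ and $\ell(z)<\ell(xw_0)$, then $z\cdot\mu$ and $x\cdot\lambda$ have different types.}
\end{equation}

Let $\hat x\in\cB$ be given by $\hat x^{-1}A^+=\rho^\vee+w_0A^+$. Every hyperplane meeting $\Pi$ separates this alcove from $A^+$. So every $x\in\cB$ lies on a chain $1,\dots,x,\dots,\hat x$ in $\cB$ whose steps are length-increasing left multiplications by elements of $S$. If $x$ is $\sigma$-fixed, there is also such a chain in $\cB^\sigma$ with steps $w_J$. The point $\hat o=\hat x(\rho^\vee)$ is a special vertex of $A^+$. The weight $\hat\nu=\hat x\cdot\lambda$ is antidominant for its stabilizer $\hat W$.

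\subsection{Periodic polynomials}
We use the conventions of \cite[\S4]{S2}. The group $W$ acts on alcoves from the right by $(uA^+)s=usA^+$. The periodic module is the free $\Z[v,v^{-1}]$-module on the alcoves, with $BC_s=Bs+v^{\pm1}B$. The sign is $+$ if $Bs$ lies on the positive side of the common wall. Lusztig's elements
$$\uP_A=\sum_Bp_{B,A}B\in A+\sum_{B\prec A}v\Z[v]B$$
are finite sums, compatible with translation by coweights. Here $B\prec A$ implies $\kappa(B)<\kappa(A)$. Write $p(B,A)=p_{B,A}(1)$, and let $d(A,B)$ be the number of hyperplanes between $A$ and $B$. We need three known facts.

\begin{enumerate}
\item[(P1)] For $x\in\cB$ one has $\uP_{x^{-1}A^+}=(w_0A^+)\uH_{w_0x^{-1}}$. In particular $p(u^{-1}A^+,x^{-1}A^+)=P(u,xw_0)$. See \cite[\S5]{L1}.
\item[(P2)] If $z=xw_0$ is longest in $zW_0$, then $\sum_uP(u,z)\,u^{-1}A^+$ is a linear combination of the values at $v=1$ of the $\uP_A$ with $A\in x^{-1}A^++Q^\vee$. This follows from (P1) and the factorization theorem of Xi \cite{X}, \cite{B}. At $v=1$, that theorem writes such a Kazhdan--Lusztig element as a Weyl character in the translations times one belonging to the box.
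\item[(P3)] The sum $\sum_B(-1)^{d(A,B)}p(w_0B,w_0A)\,p(B,C)$ vanishes unless $C=A+\gamma$ with $\gamma\in Q^\vee$. In that case it is the coefficient of $e^\gamma$ in $\prod_{\alpha\in R^+}(1-e^{\alpha^\vee})$. This is Lusztig's inversion formula for the generic polynomials, combined with Kato's expression of these through the periodic ones; see \cite{L1}, \cite{Ka}, \cite[\S6]{S2}.
\end{enumerate}

\subsection{Restricted Verma modules}
Let $\fz$ be the polynomial algebra generated by the modes of negative degree of the basic Segal--Sugawara fields. It acts on $\cO_\Lambda$, commuting with $[\g,\g]$, and it has $\dim\bar\h$ generators of weight $-n\delta$ for each $n\geq1$. By the theorem of Feigin and Frenkel \cite{FF}, \cite{AF}, $M(\kappa)$ is free over $\fz$. The restricted Verma module $\bar M(\kappa)$ is its quotient by the augmentation ideal.

We may choose the fields to be eigenvectors of $\sigma$. Their symbols are the basic invariants of $\bar\g$, on which $\sigma$ has the same eigenvalues as on $\bar\h$ \cite{Sp}. Therefore
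$$\ch^\sigma\bar M(\kappa)=\Phi^\sigma(q)[\kappa]^\sigma,\qquad\Phi^\sigma(q)=\prod_{n\ge1}\det(1-q^n\sigma\,|\,\bar\h).$$

For $\alpha\in R^+$ let $\alpha\!\downarrow\!\kappa$ be the largest of the weights $s_{\alpha+n\delta}\cdot\kappa$ below $\kappa$. K\"ubel \cite{Ku} constructed a filtration $\bar M(\kappa)^i$, with $\bar M(\kappa)^1$ the maximal submodule, such that
\begin{equation}\label{jantzen}
\sum_{i>0}\ch\bar M(\kappa)^i=\sum_{\alpha\in R^+}\sum_{i>0}\big(\ch\bar M(\alpha\!\downarrow^{2i-1}\!\kappa)-\ch\bar M(\alpha\!\downarrow^{2i}\!\kappa)\big).
\end{equation}

Let $\cK^\sigma$ be the $\C((q))$-span of the $[\kappa]^\sigma$, $\kappa\in\Lambda^\sigma$. Choosing one weight of each $\sigma$-fixed type gives a basis, and so do the corresponding $\ch^\sigma L(\kappa)$. We write $[X:\kappa]=\sum_n[X:L(\kappa-n\delta)]q^n$.

Let $\psi$ be the $\C((q))$-linear form on $\cK^\sigma$ with $\psi[u\cdot\hat\nu]^\sigma=1$ for all $u\in\hat W^\sigma$. By \eqref{transl},
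\begin{equation}\label{psi}
\psi[u\cdot\lambda]^\sigma=q^{(\lambda+\rho,\ \rho^\vee-u^{-1}\hat o)}\qquad(u\in W^\sigma).
\end{equation}
The next lemma extends a result of \cite{AF} to all special vertices.

\begin{Lemma}\label{top}
We have $[\bar M(\hat\nu):\hat\nu]=1$ and $\psi(\ch^\sigma L(\hat\nu))=\Phi^\sigma(q)$.
\end{Lemma}

\begin{proof}
If $\kappa\in\Lambda^\sigma$ is not of the type of $\hat\nu$, then $L(\kappa)$ is $J$-finite for some orbit $J\subset S\cap\hat W$. So $\psi(\ch^\sigma L(\kappa))=0$ by Proposition \ref{Z}(i).

First take $\sigma=1$. Then $\psi(\ch X)=[X:\hat\nu]\,\psi(\ch L(\hat\nu))$ for all $X$. The last factor is non-zero, as $X=M(\hat\nu)$ shows. Let $\beta$ be the positive root of $\hat W$ with $\beta\equiv\pm\alpha$ modulo $\delta$. Since $\hat\nu$ is antidominant for $\hat W$, the weights $\alpha\!\downarrow^j\!\hat\nu$ arise by applying $s_{\delta-\beta}$ and $s_\beta$ alternately, beginning with the former. So for $\kappa=\hat\nu$ the two terms in each bracket of \eqref{jantzen} are exchanged by $s_\beta\in\hat W$. Thus $\psi$ kills the right hand side, and $[\bar M(\hat\nu)^1:\hat\nu]=0$.

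For general $\sigma$ it follows that $\psi(\ch^\sigma L(\hat\nu))=\psi(\ch^\sigma\bar M(\hat\nu))=\Phi^\sigma(q)$.
\end{proof}

\subsection{From critical to positive level}
For each alcove $A$ we define a $\C((q))$-linear form on $\cK$ by
$$\varphi_A[\kappa]=\sum_nq^n\sum_{\kappa(B)=\kappa+n\delta}p(w_0B,w_0A).$$
We order the field $\R((q))$ by the sign of the lowest coefficient.

\begin{Lemma}\label{pos}
We have $\varphi_A(\ch L)\ge0$ for every simple module $L$ in $\cO_\Lambda$. The inequality is strict for $L=L(\kappa(A))$.
\end{Lemma}

\begin{proof}
Let $o+\Pi$ be the box containing $w_0A$, and put $E=o+w_0A^+$. Write $w_0A=Ez$ and $w_0E=t^{-1}A^+$ with $z,t\in W$. The $w\in W$ for which $Ew$ has the vertex $o$ form the stabilizer $W'$ of a special vertex of $A^+$, and $z$ is longest in $W'z$. By (P1), translated to $o$, we have $p(w_0u^{-1}A^+,w_0A)=P(tu^{-1},z)$.

Put $C=\sum_wP(w,z)w\in\Z W$. Then $\varphi_A(\chi)$ is the generating series of the coefficients of the $[t\cdot\lambda-n\delta]$ in $C\chi$. Since $C\chi$ is $W'$-invariant, this means that
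\begin{equation}\label{Cchi}
C\chi=\varphi_A(\chi)\sum_{w\in W'}[wt\cdot\lambda].
\end{equation}

Choose an integrable module $V=L(\eta)$ such that $\zeta=\mu+\eta$ is regular dominant of non-critical level. We apply Theorem \ref{A}(ii) with $\sigma=1$ and use $P(u,z^{-1})=P(u^{-1},z)$. It shows that the multiplicity of $L(z^{-1}\cdot\zeta-n\delta)$ in $L\otimes V$ is the coefficient of $[\zeta-n\delta]$ in
$$C(\ch L\cdot\ch V)=(C\ch L)\cdot\ch V .$$
By \eqref{Cchi}, the generating series of these multiplicities is $\varphi_A(\ch L)\,g(q)$. The series $g$ has non-negative coefficients, because they are sums of weight multiplicities of $V$. It is non-zero, because one of the weights $wt\cdot\lambda$ has the type of $\mu$. Hence $\varphi_A(\ch L)\geq0$.

Finally, $p(w_0B,w_0A)\ne0$ implies $B=A$ or $\kappa(B)>\kappa(A)$. So the coefficient of $q^0$ in $\varphi_A(\ch L(\kappa(A)))$ is $1$.
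\end{proof}

\subsection{From negative to critical level}
For $z\in W^\sigma$ longest in $zW_0$, put
$$\xi^\sigma_z=\sum_{u\in W^\sigma}\eps(uz)P^\sigma(u,z)\,[u\cdot\mu]^\sigma .$$
If $z=xw_0$, this equals $\sum_u\eps(ux)P^\sigma(u,z)[u\cdot\lambda]^\sigma$.

Choose a $\sigma$-fixed dominant integral weight $\eta$ such that $\mu'=\mu-\eta$ is regular antidominant of non-critical level. It has the same integral Weyl group $W$ as $\mu$. Let $X(z)$ be the component of $L(z\cdot\mu')\otimes L(\eta)$ in the block $\cO_\Lambda$.

\begin{Prop}\label{iso}
There is a series $m^\sigma\in1+q\C[[q]]$, independent of $z$, such that $\ch^\sigma X(z)=m^\sigma\xi^\sigma_z$. All composition factors of $X(z)$ have the type of $z\cdot\mu$.
\end{Prop}

\begin{proof}
Write the part of $[\mu']^\sigma\ch^\sigma L(\eta)$ which belongs to $\Lambda$ as $\sum_{w\in W_0^\sigma}m_w(q)[w\cdot\mu]^\sigma$. The coefficient of $q^n$ in $m_w$ is the trace of $\tau$ on the weight space of $L(\eta)$ of weight $\eta+(w\cdot\mu-\mu)-n\delta$. Since $w\cdot\mu>\mu$ for $w\ne1$, we have $m_1\in1+q\C[[q]]$, and the other $m_w$ lie in $q\C[[q]]$.

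By Theorem \ref{A}(i) and the invariance of $\ch^\sigma L(\eta)$, we obtain $\ch^\sigma X(z)$ by applying $\sum_u\eps(uz)P^\sigma(u,z)u$ to this part. That element is anti-invariant under right multiplication by $W_0^\sigma$. So the first claim holds with $m^\sigma=\sum_w\eps(w)m_w$.

Now forget $\sigma$, and suppose that $\kappa(A)$ is not of the type of $z\cdot\mu$. By (P2) and (P3) we have $\varphi_A(\xi_z)=0$. Hence
$$0=\varphi_A(\ch X(z))=\sum_\kappa[X(z):\kappa]\,\varphi_A(\ch L(\kappa)),$$
where $\kappa$ runs over representatives of the types. By Lemma \ref{pos} every term is non-negative in $\R((q))$, and so $[X(z):\kappa(A)]=0$.
\end{proof}

Thus $\xi^\sigma_z$ is a $\C((q))$-multiple of $\ch^\sigma L(z\cdot\mu)$. For $x\in\cB^\sigma$ we write
\begin{equation}\label{Fx}
\xi^\sigma_{xw_0}=F^\sigma_x(q)\,\ch^\sigma L(x\cdot\lambda).
\end{equation}
If $u\le xw_0$, then $P(u,xw_0)>0$. So (P1) shows that the highest term of $\xi_{xw_0}^\sigma$ is $[x\cdot\lambda]^\sigma$, and hence $F_x^\sigma\in1+q\C[[q]]$. It remains to compute these series.

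We shall use the following consequence of section \ref{noncrit} for $\sigma=1$. Let $z$ be longest in $zW_0$, let $sz>z$, and write $C_s\uH_z=\uH_{sz}+\sum_{z'}n_{z'}\uH_{z'}$. Each $z'$ which occurs is longest in $z'W_0$ and shorter than $z$. By \eqref{graded} and Propositions \ref{Z} and \ref{pure}, the module $U_sL(z\cdot\mu')$ is the corresponding direct sum of simple modules. So by (Z2) the module $X(z)$ has $Z_0X(z)=Z_2X(z)=0$, and
\begin{equation}\label{UX}
U_sX(z)=X(sz)\oplus\bigoplus_{z'}X(z')^{\oplus n_{z'}} .
\end{equation}

\subsection{The series $F_x$}

\begin{Prop}\label{const}
For $\sigma=1$, the series $F_x$ does not depend on $x\in\cB$.
\end{Prop}

\begin{proof}
\emph{Step 1: the initial module.} Choose a point in the alcove space of $\g$ which lies over our origin. It is in the closure of an alcove of $\g$ lying over $A^+$. A minimal gallery from the fundamental alcove of $\g$ to this one crosses no integral wall. We apply the corresponding equivalences $T_i$, which do not change the $F_x$. So we may assume that $\pm R^+$ is the set of integral roots in $\Delta_K$ for a proper subset $K\subset I$.

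Choose $\eta$ orthogonal to $\Delta_K$ and large on the other simple coroots. Put $\lambda'=w_0\cdot\mu'=\lambda-\eta$. A composition factor of the module induced from $L_K(\lambda')$ has highest weight $u\cdot\mu'$ with $u\le w_0$. This weight lies in $\lambda'+\Z\Delta_K$, so it is also the highest weight of a composition factor of $L_K(\lambda')$. Therefore the induced module is $L(\lambda')$.

Let $Y_1$ be the module induced from $L_K(\lambda)=L_K(\lambda')\otimes\C_\eta$. Its homology is that of $L(\lambda')$, shifted by $\eta$. So \eqref{graded} gives
$$h(Y_1)=\sum_{u\in W_0}(-v)^{\ell(u)}e_{u\cdot\lambda},$$
and $Y_1$ has parity $0$. By the tensor identity, $X(w_0)$ has an ascending filtration by modules induced from simple $\fl$-modules $L_K(\kappa)$. By Proposition \ref{iso}, only $\kappa\in\lambda+\Z\delta$ occur. So the subquotients are the shifts $Y_1\otimes\C_{-n\delta}$, and their multiplicities are the coefficients of $m(q)$.

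\emph{Step 2: the homology of $X(z)$.} Map the periodic module to our formal sums by $u^{-1}A^+\mapsto\eps(u)e_{u\cdot\lambda}$. This map turns right multiplication by $C_s$ into $c_s$. Let $b_z$ be $\eps(zw_0)$ times the image of $(w_0A^+)\uH_{z^{-1}}$. Then $b_{w_0}=h(Y_1)$, and for $sz>z$ we have $-c_sb_z=b_{sz}+\sum n_{z'}b_{z'}$.

Let $q$ act by $e_\kappa\mapsto e_{\kappa-\delta}$. Step 1, equation \eqref{UX} and Proposition \ref{Z}(iii) show by induction on $\ell(z)$ that $X(z)$ has parity $\ell(zw_0)$, and that
$$h(X(z))=m(q)\,b_z .$$

\emph{Step 3: moving along a chain.} Fix a chain from $1$ to $\hat x$ through a given element of $\cB$. Let $x\to sx$ be one of its steps. By \eqref{UX}, \eqref{short} and Proposition \ref{iso}, $X(sxw_0)$ is the only summand of $U_sX(xw_0)$ with composition factors of the type of $sx\cdot\lambda$. So if $Y$ is a subquotient of $X(xw_0)$, then $U_sY$ is the direct sum of a module of this type and a module without composition factors of this type. The first summand is an exact functor of $Y$, which commutes with the shifts by $\delta$.

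Applying these functors successively to $Y_1$, we obtain a module $Y_x$ for each $x$ in the chain. It has parity $\ell(x)$ by Proposition \ref{Z}(iii). The module $X(xw_0)$ is filtered by its shifts, with multiplicities $m(q)$. Since $h$ is additive on this filtration, Step 2 gives $h(Y_x)=b_{xw_0}$.

In particular $\ch Y_x=\xi_{xw_0}$, so that $F_x=[Y_x:x\cdot\lambda]$. By (P1), the value of $b_{xw_0}$ at $v=0$ is $e_{x\cdot\lambda}$. So $H_0(\n^-,Y_x)$ is one-dimensional, and $Y_x$ is a highest weight module. By exactness,
$$F_{sx}=F_x\cdot[U_sL(x\cdot\lambda):sx\cdot\lambda].$$
The last factor has non-negative coefficients, and its lowest term must be $1$. Therefore $F_x\le F_{sx}$ coefficientwise.

\emph{Step 4: the center.} Let $\fa\subset\fz$ be the annihilator of $Y_1$, and let $H(q)$ be the Hilbert series of $\fz/\fa$. Applying $\fz/\fa$ to the generator of $Y_1$ gives linearly independent singular vectors. So $H\le F_1$ coefficientwise.

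By (Z2), the ideal $\fa$ kills every $Y_x$. Hence $Y_{\hat x}$ is a quotient of $M(\hat\nu)/\fa M(\hat\nu)$. The latter module is filtered by shifts of $\bar M(\hat\nu)$, with multiplicities $H(q)$. So Lemma \ref{top} gives $F_{\hat x}\le H$. Altogether,
$$H\le F_1\le F_x\le F_{\hat x}\le H .\qedhere$$
\end{proof}

\begin{Prop}\label{const2}
For any $\sigma$, the series $F^\sigma_x$ does not depend on $x\in\cB^\sigma$.
\end{Prop}

\begin{proof}
Let $x\to w_Jx$ be a step of a chain in $\cB^\sigma$, and put $y=xw_0$ and $L=L(x\cdot\lambda)$. Let $L'$ be a simple module of the type of $w_Jx\cdot\lambda$. We first show that $L'$ does not occur in $Z_bL$ for $b\neq d$. For $d=1$ this holds because $L$ is $s$-free. So we may assume that we are in case (a) of Lemma \ref{move}.

Let $I'$ be the injective hull of $L'$ in the truncation of $\cO^J$. Then $\Ext^b(X,I')=\Hom(Z_bX,I')$. For a simple module $L_1$, let $b(L_1)$ be the least $b$ for which $\Ext^b(L_1,I')\ne0$, and suppose that it is finite. If $L_1$ is $J$-finite, then $L_1=L'$ by (Z1).

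Otherwise $L_1$ is $s$-free for some $s\in J$. As $I'$ is $s$-finite, we have
$$\Ext^b(L_1,I')=\Ext^{b-1}_{\cO^{\{s\}}}(U_sL_1,I').$$
By (Z1) and the Grothendieck spectral sequence, the lowest non-zero $\Ext$ group between two $s$-finite modules is the same in $\cO^{\{s\}}$ and in $\cO$. So $U_sL_1$ has a composition factor $L_2$ with $b(L_2)<b(L_1)$.

It follows that $L'$ is reached from $L$ in at most $b(L)$ steps, each of which takes a composition factor of some $U_s$. Now $L$ occurs in $X(y)$. By \eqref{UX} and exactness, $L'$ occurs in some $X(z)$ with $\ell(z)\le\ell(y)+b(L)$. So \eqref{short} gives $b(L)\ge d$. By (Z3), $L'$ does not occur for $b>d$ either.

Next we count the occurrences for $b=d$. Multiplication in the Hecke algebra of $W$ gives
$$\sum_{w\in W_J}(-1)^{d-\ell(w)}w\,\xi_y=\xi_{w_Jy}+\sum_{\ell(z)<\ell(w_Jy)}a_z\xi_z ,$$
with each $z$ longest in $zW_0$. By \eqref{short}, the last sum does not involve the type of $w_Jx\cdot\lambda$. Since $F_x=F_{w_Jx}$, Proposition \ref{Z}(ii) yields $[Z_dL:w_Jx\cdot\lambda]=1$.

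So the modules $Z_bL$ together have exactly one composition factor of this type, namely $L(w_Jx\cdot\lambda)$. By Proposition \ref{Z}(ii), the component of $(w_J-1)\ch^\sigma L$ of this type is $c\ch^\sigma L(w_Jx\cdot\lambda)$ for a constant $c$. On the other hand, the Hecke algebra of $W^\sigma$ gives
$$(w_J-1)\xi^\sigma_y=\xi^\sigma_{w_Jy}+\sum_{\ell(z)<\ell(w_Jy)}a'_z\xi^\sigma_z .$$
Comparing the components of this type, we get $cF^\sigma_x=F^\sigma_{w_Jx}$. Both series have constant term $1$, so $c=1$.
\end{proof}

\subsection{The character formula}
We find the common value $F^\sigma$ by applying $\psi$ to \eqref{Fx} with $x=\hat x$. In view of \eqref{psi}, consider
$$G=\sum_{u\in W^\sigma}\eps(u\hat x)P^\sigma(u,\hat xw_0)\,e^{u^{-1}\hat o}.$$
This is a $W_0^\sigma$-anti-invariant combination of $\sigma$-fixed coweights. So it is determined by its strictly dominant terms.

Suppose that $u\le\hat xw_0$ and that $u^{-1}\hat o$ is strictly dominant. Then the alcove $u^{-1}A^+$ is dominant. It lies above all hyperplanes $\alpha=n$ with $n<\alpha(\rho^\vee)$, so $\ell(u)\ge\ell(\hat x)$. Also $u$ is shortest in $uW_0$, so $u\le\hat x$. Hence $u=\hat x$, and $G=\sum_{w\in W_0^\sigma}\eps(w)e^{w\rho^\vee}$. Now Lemma \ref{top} gives
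$$F^\sigma(q)\,\Phi^\sigma(q)=\sum_{w\in W_0^\sigma}\eps(w)\,q^{(\lambda+\rho,\ \rho^\vee-w\rho^\vee)} .$$
Together with \eqref{Fx}, this is our second formula.

\begin{Theorem}\label{B}
Let $\g$ be an untwisted affine Lie algebra, $\sigma$ a diagram automorphism, and $\nu$ a regular critical weight fixed by $\sigma$. Write $\nu=x\cdot\lambda$ with $x\in\cB$ and $\lambda$ dominant for $W_0$, as in section \ref{alc}. Then
$$\ch^\sigma L(\nu)=
\frac{\prod_{n\ge1}\det(1-q^n\sigma\,|\,\bar\h)}{\sum_{w\in W_0^\sigma}\eps(w)\,q^{(\lambda+\rho,\,\rho^\vee-w\rho^\vee)}}
\ \sum_{u\in W^\sigma}\eps(ux)P^\sigma(u,xw_0)\,\ch^\sigma M(u\cdot\lambda).$$
\end{Theorem}

For $\sigma=1$ the denominator is $\prod_{\alpha\in R^+}(1-q^{(\lambda+\rho,\alpha^\vee)})$. If moreover $x=1$ and $W_0$ is the Weyl group of $\bar\g$, we recover the formula of \cite{A}.

\begin{Cor}[Feigin--Frenkel conjecture]\label{FF}
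Let $\Lambda$ be a regular critical block of an untwisted affine Lie algebra. For every $\kappa\in\Lambda$ and every alcove $A$,
$$[\bar M(\kappa):L(\kappa(A))]=\sum_{B:\ \kappa(B)=\kappa}p_{w_0B,\,w_0A}(1).$$
\end{Cor}

\begin{proof}
The right hand side is unchanged if we move the origin to another special point, because the periodic polynomials are translation invariant. So each simple module may be treated with the origin adapted to it. Theorem \ref{B}, (P1) and (P3) then show that $\varphi_A(\ch L(\kappa(C)))$ equals $\Phi(q)$ for $C=A$, and vanishes if $C\notin A+Q^\vee$. Applying $\varphi_A$ to $\ch\bar M(\kappa)=\Phi(q)[\kappa]$ gives $[\bar M(\kappa):\kappa(A)]=\varphi_A[\kappa]$. The claim is the coefficient of $q^0$.
\end{proof}

The sum over $B$ is needed because, by \eqref{transl}, different alcoves can have the same weight.

\section{Appendix: The parameters for the automorphisms $\sigma_c$}

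The table gives the parameters $\ell(w_J)$ in Theorem \ref{A} for integral weights and the automorphisms $\sigma_c$ considered in \cite{W}. An orbit of $r$ orthogonal nodes has parameter $r$, and an orbit of type $A_2$ has parameter $3$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}\hline
$G$ & $\g$ & parameters\\\hline
SL$_n/\Z_r$, $r<n$ & $A_{n-1}^{(1)}$ & $r,\dots,r$\\
SO$_{2n+1}$, $n\ge3$ & $B_n^{(1)}$ & $2,1,\dots,1$\\
Sp$_{4n}/\Z_2$ & $C_{2n}^{(1)}$ & $2,\dots,2,1$\\
Sp$_{4n+2}/\Z_2$ & $C_{2n+1}^{(1)}$ & $2,\dots,2,3$\\
SO$_{2n}$ & $D_n^{(1)}$ & $2,1,\dots,1,2$\\
Spin$_{4n}/\Z_2^\pm$ & $D_{2n}^{(1)}$ & $2,\dots,2,1$\\
PSO$_{4n+2}$ & $D_{2n+1}^{(1)}$ & $4,2,\dots,2,3$\\
E$_6/\Z_3$ & $E_6^{(1)}$ & $3,3,1$\\
E$_7/\Z_2$ & $E_7^{(1)}$ & $2,2,2,1,1$\\\hline
\end{tabular}
\end{center}

In the first row the parameters are equal, so the $P^\sigma(x,y)$ are values of the ordinary Kazhdan--Lusztig polynomials of $W^\sigma$. In the second row they are not. Put $s=s_2$ and $t=s_0s_1$, with parameters $1$ and $2$. Then
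$$\uH_{sts}=C_sC_tC_s,\qquad\uH_{tst}=C_tC_sC_t-(v+v^{-1})C_t,$$
so that $P^\sigma(1,sts)=2$ and $P^\sigma(1,tst)=0$. For dominant integral $\lambda$, these are the coefficients of $\ch^\sigma L(sts\cdot\lambda)$ and $\ch^\sigma L(tst\cdot\lambda)$ in $\ch^\sigma M(\lambda)$. For the orbit Lie algebra both multiplicities equal $1$, since $s$ and $t$ generate a dihedral group. The twining characters of Verma modules are those of the orbit Lie algebra \cite{FSS}. So the corresponding statement for irreducible modules fails for some non-integrable weights.

\end{document}
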